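\documentclass[11pt,oneside]{amsart}
\usepackage{geometry,amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\def\QQ{\mathbb Q}\def\RR{\mathbb R}\def\ZZ{\mathbb Z}\def\PP{\mathbb P}
\def\cC{\mathcal C}\def\cD{\mathcal D}\def\cE{\mathcal E}\def\cF{\mathcal F}
\def\cH{\mathcal H}\def\cL{\mathcal L}\def\cN{\mathcal N}\def\cO{\mathcal O}
\def\cP{\mathcal P}\def\cU{\mathcal U}\def\cV{\mathcal V}\def\cW{\mathcal W}
\def\cX{\mathcal X}\def\cY{\mathcal Y}
\def\fb{\mathfrak b}\def\fd{\mathfrak d}\def\fe{\mathfrak e}
\def\age{\operatorname{age}}\def\Aut{\operatorname{Aut}}\def\Spec{\operatorname{Spec}}
\def\Pic{\operatorname{Pic}}\def\ind{\operatorname{ind}}
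\def\GL{\mathrm{GL}}\def\SL{\mathrm{SL}}\def\N{\mathrm N}\def\B{\mathrm B}
\def\orb{\mathrm{orb}}\def\PEff{\overline{\mathrm{Eff}}}\def\BM{\mathrm{BM}}

\begin{document}
\title{The Batyrev--Manin conjecture: from varieties to DM stacks}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
To a DM stack over a number field with a height function, we attach two smooth projective varieties with big divisors. We prove that the Batyrev--Manin conjecture for these varieties implies the conjecture of Darda--Yasuda for the stack, and that the orbifold $a$- and $b$-invariants are the classical invariants of the varieties. In particular, for every finite group, the strong form of Malle's conjecture, with a thin subset removed, follows from the Batyrev--Manin conjecture for compactifications of a linear quotient. For symmetric groups and many other groups, we prove an equivalence. The leading constant behaves differently. Using the distribution of cubic fields, we show that the formula of Peyre and Batyrev--Tschinkel is false for an open cone of ample line bundles on a smooth Fano variety, whichever exceptional set is removed.
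\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Batyrev and Manin \cite{BM} predict how many rational points of a variety have height at most $B$. Malle \cite{Mal} predicts how many $G$-extensions of a number field have discriminant at most $B$. Both predictions have the shape
\[
CB^{a}(\log B)^{b-1},
\]
and both are now understood to require the removal of a thin subset \cite{Pey03,Klu}. It is natural to ask whether the second conjecture is a consequence of the first.

Ellenberg--Venkatesh \cite{EV} compared the two conjectures. Yasuda \cite{Yas15} matched their exponents by means of the McKay correspondence, and gave heuristic arguments leading from one to the other. Later work placed both conjectures inside a larger one. Ellenberg--Satriano--Zureick-Brown \cite{ESZ} proposed a weak conjecture for stacks. Darda--Yasuda \cite{DY} proposed an asymptotic formula, whose exponents are read off from an \emph{orbifold pseudo-effective cone}. Their conjecture has been checked in special cases, for instance \cite{DY2,DH}. For classifying stacks, Loughran--Santens \cite{LS} added a prediction of the leading constant.

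We prove here that the larger conjecture is contained in the original one, taken for big divisors. Let $\cX$ be a nice stack with rationally connected coarse moduli space. Consider the height defined by a big line bundle $\cL$ and a positive rational raising function $c$, normalized so that $a(\cL,c)=1$. We construct two smooth projective varieties with big $\QQ$-divisors, $(X,L)$ and $(X',L')$, both birational to a vector bundle over $\cX$. Theorem \ref{thm:cone} identifies the orbifold pseudo-effective cone of $\cX$ with a linear projection of $\PEff(X)$. From it we get
\[
a(L)=a(L')=1,\qquad b(L)=b(L')=b(\cL,c).
\]
Our main result, Theorem \ref{thm:main}, says that \emph{the Batyrev--Manin conjecture for $(X,L)$ and $(X',L')$ implies the Darda--Yasuda conjecture for $(\cX,\cL,c)$.} The conclusion is a true asymptotic formula. We assume nothing about leading constants, error terms or uniformity in families.

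The construction has three ingredients. A Hilbert scheme turns each twisted sector into a divisor. A $\mathbb G_m$-torsor then ties the size of a vector to the height of the point below it. As a result, every fiber contains so many rational points that they can be counted exactly, and a thin subset cannot hide them. Finally, a blowup converts the tail estimate of a squarefree sieve into another instance of the conjecture. The first ingredient comes from the McKay correspondence \cite{IN,Yas06}. The second is close in spirit to Peyre's use of several heights at once \cite{Pey21}; see \cite{Bon} for the passage from several heights to one.

Taking $\cX=\B G$, we deduce the following from the conjecture for varieties (Corollary \ref{cor:malle}): the weak form of Malle's conjecture for all groups, the strong form for all groups after a thin subset is removed, and the strong form as Malle stated it for symmetric groups and simple groups. If the elements of minimal index are involutions, as they are for $S_n$, then the conjecture for $\B G$ is \emph{equivalent} to the conjecture for the single pair $(X,L)$ (Theorem \ref{thm:converse}).

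Darda and Yasuda also ask whether Peyre's constant can be translated to stacks \cite[Rem.~9.19]{DY}. Reading the dictionary backwards, we find that the formula of Peyre \cite{Pey95} and Batyrev--Tschinkel \cite{BT}, which is part of Manin's conjecture as stated in \cite{LST}, already fails for varieties. Theorem \ref{thm:peyre} disproves it on the smooth Fano variety $\mathrm{Hilb}^3(\PP^3)$, for all polarizations on one side of the anti-canonical ray. Corrections caused by abelian covers are known \cite{GMO} and are accounted for by algebraic Brauer classes \cite{CLTT}. Our example has a non-abelian origin and survives such corrections.

The results have the following limits. The divisors $L$ and $L'$ are big, as allowed in \cite{DY}, but we do not claim that they are nef. We do not claim that the conjecture holds for all big divisors either; Theorem \ref{thm:main} concerns each stack separately. No new case of Malle's conjecture is proved unconditionally. Theorem \ref{thm:peyre} does not affect the anti-canonical height itself.

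Section \ref{sec:form} fixes the form of the conjecture. Section \ref{sec:constr} constructs the varieties, and Section \ref{sec:cone} computes their invariants. In Section \ref{sec:fibers} we count points in fibers, and in Section \ref{sec:main} we prove the main theorem. Section \ref{sec:malle} treats Malle's conjecture and Section \ref{sec:peyre} the leading constant.

\subsection{Notation}
We use the terminology of \cite{DY}. The base is a number field $F$. Its places are denoted by $w$, with residue cardinality $q_w$ (and $q_w=e$ at infinity). For a finite set $S$ of places, $F_S=\prod_{w\in S}F_w$.

Throughout, $\cX$ is a nice stack whose coarse moduli space is geometrically rationally connected. The letter $\cY$ denotes a twisted sector. If $\cY$ contains $(x,\iota\colon\mu_l\hookrightarrow\Aut(x))$, then $\cY^j$ is the sector determined by $\iota^j$. The residue of a local point $x$ is $\psi(x)$.

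A class $\theta=\theta_0+\sum\theta_\cY[\cY]\in\N^1_\orb(\cX)$ pairs with a stacky curve $f$ by
\[
(f,\theta)=\deg f^*\theta_0+\sum_{p\text{ stacky}}\theta_{\cY_p}.
\]
The cone $\PEff_\orb(\cX)$ consists of the classes that are non-negative on general members of covering families. We put $K_\orb=[\omega_\cX]+\sum(\age(\cY)-1)[\cY]$. If $a(\cL,c)=1$, then $b(\cL,c)$ is the dimension of the face of the dual cone orthogonal to $K_\orb+[\cL,c]$. Tensor products of line bundles are often written additively.

\section{Thin subsets; the form of the conjecture}\label{sec:form}

\begin{defn}
A morphism to $\cX$ from an integral DM stack of finite type is \emph{thin} if it is representable, generically finite onto its image, and not birational. A \emph{full thin subset} of $\cX\langle F\rangle$ is the union of the images of the $F$-points under finitely many thin morphisms. A \emph{thin subset} is any subset of a full one.
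\end{defn}

\begin{defn}\label{def:BM}
Let $(\cL,c)$ be big with $a(\cL,c)=1$. Put $b=b(\cL,c)$ and $\Phi(B)=B(\log(B+2))^{b-1}$. We write $\BM(\cX,\cL,c)$ for the following assertion. There is a thin subset $T_0$ such that, for every full thin subset $T\supset T_0$ and every height function $H$ of $(\cL,c)$,
\[
\#\{x\in\cX\langle F\rangle\setminus T\mid H(x)\le B\}\sim C\,\Phi(B)\quad(B\to\infty)
\]
with some $C>0$. For a variety with a big $\QQ$-divisor, we write $\BM(X,L)$.
\end{defn}

\begin{rem}
For adequate pairs with Zariski dense $F$-points, this is predicted by \cite[Conj.~9.10, 9.16]{DY}, where $T_0$ is the union of the breaking thin subsets. We leave $T_0$ unspecified in both the hypothesis and the conclusion.
\end{rem}

\begin{lem}\label{lem:test}
Suppose that $\cX$ is a variety or has dimension zero, and that $\BM(\cX,\cL,c)$ holds. For $T$ and $H$ as above and every continuous function $\phi$ on $\cX\langle F_S\rangle$, the quantity $\Phi(B)^{-1}\sum_{x\notin T,\,H(x)\le B}\phi(x)$ converges.
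\end{lem}

\begin{proof}
Place the mass $\Phi(B)^{-1}$ at each point $(x,H(x)/B)$ of $\cX\langle F_S\rangle\times\RR_{>0}$, and let $\mu$ be a weak limit point of these measures. If $r=\prod r_w$ with each $r_w$ positive and continuous, then $H/r$ is again a height function. Let $C(r)$ be its constant. Then $\mu\{(x,t)\mid t\le sr(x)\}=sC(r)$ for all $s>0$.

Let $r_w$ decrease to the indicator function of a closed set $A_w$. This determines $\mu(\prod A_w\times(0,s])$, and hence $\mu$. Thus the measures converge. The set $\{t=1\}$ is $\mu$-null, so the lemma follows.
\end{proof}

Until the end of Section \ref{sec:main}, we fix a big $\QQ$-line bundle $\cL$ (trivial if $\dim\cX=0$) and a positive $\QQ$-valued raising function $c$ with $a(\cL,c)=1$. We put $\eta=[\cL,c]$.

\section{Twisted sectors as divisors}\label{sec:constr}

\subsection{A Hilbert scheme}
By \cite[Th.~4.4, 5.3]{Kre}, $\cX$ is a quotient stack. It carries a vector bundle $\cE$ whose fiber at each geometric point $x$ contains all irreducible representations of $\Aut(x)$. Let $n$ be its rank and put $m=n+2$.

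For every $\iota\colon\mu_l\hookrightarrow\Aut(x)$, all characters of $\mu_l$ occur in $\cE_x$. Moreover, only the elements of $\iota(\mu_l)$ act as scalars on the fixed space $\cE_x^\iota$. Both facts are seen on the regular representation.

Let $\cP$ be the bundle of lines in $\cE^{\oplus m}$, and let $v_1,\dots,v_m$ be the universal sections of $\cE(1)$. The connected components of the Hilbert scheme of $\cP$ are quasi-projective \cite[Th.~1.5]{OS}. Over a field $K$, put $\cD_l=[\Spec(K[t]/(t^l))/\mu_l]$.

\begin{defn}
Let $P$ be the locus in the Hilbert scheme of those closed substacks $\cC\subset\cP$ which satisfy the following conditions geometrically:
\begin{enumerate}
\item $\cC\cong\cD_l$ for some $l\ge1$;
\item $\cO(1)|_\cC$ is trivial;
\item $v_1,\dots,v_m$ span the $n$-dimensional space $H^0(\cC,\cE(1))$.
\end{enumerate}
Let $E\subset P$ be the locus where $l>1$, and let $\cF$ be the bundle with fibers $H^0(\cC,\cE(1))$.
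\end{defn}

\begin{lem}\label{lem:chart}
The locus $P$ is a smooth quasi-projective variety. The complement $P\setminus E$ is the open substack of $\cP$ where the $v_i$ span $\cE(1)$. The locus $E$ is a smooth divisor, with one component $E_\cY$ for each twisted sector.
\end{lem}

\begin{proof}
Near a point $\cC$ of $E$, the stack $\cP$ is the quotient of a smooth germ by $\mu_l$. Choose eigencoordinates $z_1,\dots,z_d$ of weights $0\le a_i<l$, with $z_1|_\cC=t$ and $a_1=1$. The flat deformations of $\cC$ are
\begin{equation}\label{eq:chart}
z_1^l=s,\qquad z_i=y_iz_1^{a_i}\quad(2\le i\le d).
\end{equation}
So $s,y_2,\dots,y_d$ are local coordinates on the Hilbert scheme. The substack \eqref{eq:chart} is $\cD_l$ for $s=0$ and a point for $s\ne0$. Conditions (2) and (3) are open. Hence $P$ is open and smooth, and $E=\{s=0\}$.

Conversely, take a representable morphism $\cD_l\to\cX$ and $m$ sections spanning $H^0(\cD_l,\cE)$. By the two properties of $\cE$, the resulting morphism $\cD_l\to\cP$ is bijective on stabilizers and injective on tangent spaces. It is therefore a closed immersion. For $l=1$, this describes $P\setminus E$. For $l>1$, these data over a fixed $(x,\iota)$ form a nonempty open subset of an affine space. Thus $E$ maps onto the union of the twisted sectors, with geometrically irreducible fibers of locally constant dimension.
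\end{proof}

A power of any line bundle on $\cP$ descends to the coarse moduli space, and can be pulled back to $P$. For an orbifold class $\theta$, we put
\[
\theta^\sharp=\theta_0+\sum\theta_\cY E_\cY .
\]
We also put $\delta_\cE=[\det\cE]-\sum\age(\cY;\cE)[\cY]$.

\begin{lem}\label{lem:K}
We have $\det\cF=n\cO(1)+\delta_\cE^\sharp$ and $K_P=K_\orb^\sharp-m\det\cF$.
\end{lem}

\begin{proof}
Let $e_j$ be a local eigenbasis of $\cE$, of weights $0\le b_j<l$. Then
\begin{equation}\label{eq:basis}
z_1^{b_1}e_1,\ \dots,\ z_1^{b_n}e_n
\end{equation}
is a basis of $\cF(-1)$. This gives the first formula.

Next, $dz_1\cdots dz_d=l^{-1}s^{\sum a_i/l-1}\,ds\,dy_2\cdots dy_d$, and $\sum a_i/l=\age(\cY)+m\age(\cY;\cE)$. Since $K_\cP=\omega_\cX-mn\cO(1)-m\det\cE$, the second formula follows.
\end{proof}

Let $\cO$ be a discrete valuation ring, either containing $F$ or equal to $\cO_w$ for $w$ outside a fixed finite set. Let $\mathfrak m$ be its maximal ideal. A point $x$ of $\cX$ over the fraction field extends uniquely to a representable morphism from a root stack of $\Spec\cO$ \cite[Lem.~2.16]{DY}. The sections of $\cE$ over this root stack form a lattice $\Lambda_x\subset\cE_x$.

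\begin{lem}\label{lem:arc}
\begin{enumerate}
\item If $v$ is an $m$-tuple generating $\Lambda_x$, then $(x,[v])$ extends to an $\cO$-point of $P$. This point meets $E_{\psi(x)}$ transversally if $\psi(x)$ is twisted, and misses $E$ otherwise.
\item Let $u\in P(\cO)$ lie over $x$ and have contact order $j$ with $E$, along $E_\cY$ if $j>0$. Then $\psi(x)=\cY^j$ and $\mathfrak m^j\Lambda_x\subset u^*\cF(-1)\subset\Lambda_x$. The second inclusion is an equality if $j\le1$.
\end{enumerate}
\end{lem}

\begin{proof}
In (1), the tuple $v$ embeds the root stack in $\cP_\cO$ as a flat family with special fiber $\cD_l$. The root stack is regular, so $s$ is a uniformizer.

In (2), the family is $[\Spec(\cO[t]/(t^l-s))/\mu_l]$ with $\operatorname{ord}s=j$, after an unramified extension. Its normalization is the root stack attached to $x$, and $t$ has valuation $j/l$. The conductor contains $s$, and is trivial for $j\le1$.
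\end{proof}

\subsection{The varieties $X$ and $X'$}
Let $k$ be a sufficiently large and divisible integer, and put
\[
\cH=\eta^\sharp,\qquad\cN=(k\eta-\delta_\cE)^\sharp,\qquad\kappa=m(n+1)k .
\]
By Lemma \ref{lem:K}, $\cN$ is a line bundle on $P$.

\begin{defn}
Let $X^\circ\to P$ be the space of pairs consisting of a nonzero vector of $\cO(-1)\otimes\cH^k$ and a vector $v'$ of $\cN^{\oplus m}$. Put $U=X^\circ\setminus E$.
\end{defn}

Thus $U$ is an open part of the vector bundle
\[
\cV=(\cE\otimes\cL^k)^{\oplus m}\oplus(\det\cE^{-1}\otimes\cL^k)^{\oplus m}
\]
over $\cX$, namely the set of $(x,v,v')$ such that $v$ spans. Let $\pi\colon U\to\cX$ be the projection. On $X^\circ$ we have $\cO(1)=k\cH$, so Lemma \ref{lem:K} gives
\begin{equation}\label{eq:KX}
K_{X^\circ}=K_P-m\cN=(K_\orb-\kappa\eta)^\sharp .
\end{equation}

The group $\GL_m\times\GL_m$ acts on $X^\circ$. Let $X$ be a smooth projective equivariant compactification whose boundary $\partial$ is a divisor. It is geometrically rationally connected by \cite{GHS}, because it is fibered over the coarse moduli space of $\cX$ with unirational general fibers. We extend $E$ and $\cH$ to $X$, and put
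\[
L_\lambda=(1+\kappa)\cH+\lambda\partial .
\]

Let $Y\subset X^\circ$ be the zero locus of the section $v_1$ of $\cF$. The $v_i$ generate $\cF$, and all their nonzero linear combinations are $\GL_m$-equivalent. By Bertini's theorem, $Y$ is therefore smooth of codimension $n$ and transversal to $E$. Take closures in $X$. Let $X'\to X$ be a log resolution of the ideal $I_E+I_Y^2$ which is an isomorphism over $U$, and let $D$ be the divisor of this ideal on $X'$. For large $\lambda$, we put
\[
L=L_{\lambda+1},\qquad L'=L_\lambda-\tau D,\qquad\tau=\frac{2n+1}4 .
\]

\section{The orbifold pseudo-effective cone; $a$- and $b$-invariants}\label{sec:cone}

The complement of $P\setminus E$ in $\cP$ has codimension at least two. Hence
\[
\Pic(P)_\QQ=\Pic(\cX)_\QQ\oplus\QQ\,\cO(1)\oplus\bigoplus\QQ E_\cY .
\]
By rational connectedness, numerical and $\QQ$-linear equivalence agree on $X$ and on $\cX$. So $\theta\mapsto\theta^\sharp$ identifies $\N^1_\orb(\cX)$ with $\Pic(X^\circ)_\RR$. Restriction gives a surjection
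\[
\rho\colon\N^1(X)\to\N^1_\orb(\cX),
\]
whose kernel is spanned by the components of $\partial$.

We use the following facts about a smooth projective variety of dimension $d$. For a big divisor $A$, let $M_j$ be the moving part of $|jA|$ on a resolution of its base ideal. The curve classes $M_j^{d-1}/j^{d-1}$ push forward to a convergent sequence, with limit $\langle A^{d-1}\rangle$.
\begin{enumerate}
\item[(a)] A class that is non-negative on every $\langle A^{d-1}\rangle$ is pseudo-effective. This is what the proof of the duality theorem in \cite{BDPP} establishes; see also \cite{BFJ}.
\item[(b)] For a prime divisor $\Gamma$ with strict transform $\widetilde\Gamma$, we have $M_j^{d-1}\cdot\widetilde\Gamma/j^{d-1}\to\langle A^{d-1}\rangle\cdot\Gamma$. Indeed, both sides equal the restricted volume, which is zero if $\Gamma$ lies in the augmented base locus \cite[Th.~B, C]{BFJ}, \cite[Th.~2.13]{ELMNP}.
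\end{enumerate}

\begin{thm}\label{thm:cone}
We have $\rho(\PEff(X))=\PEff_\orb(\cX)$.
\end{thm}

\begin{proof}
For the inclusion $\subset$, it suffices to treat a class $\theta$ such that $\theta^\sharp$ has a nonzero section on $X^\circ$. Expanding this section along the fibers of $X^\circ\to P$, we get a nonzero section on $P$ of
\[
\theta^\sharp+e(\cO(1)-k\cH)-e'\cN\qquad(e\in\ZZ,\ e'\ge0).
\]
Let $f$ be a general member of a covering family, and let $W$ be the pushforward of $f^*\cE$ to the coarse curve. The generating tuples form an open subset of $\PP(W^{\oplus m})$ whose complement has codimension at least two. By Lemma \ref{lem:arc}(1), this subset maps to $P$, and each $\xi^\sharp$ pulls back to a line bundle of degree $(f,\xi)$ from the curve. Our section does not vanish identically there. Comparing slopes in $\operatorname{Sym}^e((W^{\oplus m})^\vee)$, we get $e\ge0$ and
\[
(f,\theta)\ge e\bigl(k(f,\eta)+\mu_{\min}(W)\bigr)+e'(f,k\eta-\delta_\cE).
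\]

Choose an ample $A$ such that $\cE\otimes A$ is nef. If $f$ has $r$ stacky points, then $\mu_{\min}(W)\ge-(f,A)-r$. Since $\cL$ is big and $c$ is positive, $(f,A)+r\ll(f,\eta)$. So both terms on the right are non-negative once $k$ is large, independently of $f$.

For the inclusion $\supset$, let $\theta\in\PEff_\orb(\cX)$. Take a smooth compactification $\overline P$ of $P$ that maps to the coarse moduli space of $\cX$, with boundary divisor $\partial_P$. We claim that $\theta^\sharp+\lambda_0\partial_P$ is pseudo-effective for $\lambda_0=\max|\theta_\cY|$. Pulling it back to $X$ then finishes the proof.

Work over $\overline F$. Let $A$ be a big divisor on $\overline P$, and let $C_j$ be the intersection of $d-1$ general members of $|M_j|$. These curves give a covering family of stacky curves $f_j$ on $\cX$. By (b) and Bertini's theorem, all but $o(j^{d-1})$ of the intersection number of $C_j$ with $E+\partial_P$ comes from transversal intersections at general points of the components.

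Such a point on $E_\cY$ is a stacky point with sector $\cY$, by Lemma \ref{lem:arc}(2). Any other stacky point lies over $E\cup\partial_P$ and contributes at most $\lambda_0$. Therefore
\[
0\le(f_j,\theta)\le(\theta^\sharp+\lambda_0\partial_P)\cdot C_j+o(j^{d-1}).
\]
The claim follows from (a).
\end{proof}

\begin{cor}\label{cor:ab}
For large $\lambda$, the divisors $L$ and $L'$ are big, $a(L)=a(L')=1$, and $b(L)=b(L')=b(\cL,c)$.
\end{cor}

\begin{proof}
For large $k$, the class $\rho(L_\lambda-\tau E)$ lies in the interior of $\PEff_\orb(\cX)$. It is thus the image of a big class, and $L_\lambda-\tau E$ is big for large $\lambda$. As $D$ is at most the pullback of $E$, both $L$ and $L'$ are big.

By \eqref{eq:KX}, $\rho(K_X+L_\lambda)=K_\orb+\eta$. By the theorem, for large $\lambda$, the class $K_X+L_\lambda$ is the sum of a pseudo-effective class and an arbitrarily large multiple of $\partial$. A functional that is non-negative on $\PEff(X)$ and vanishes on this class must kill the components of $\partial$, and hence factor through $\rho$. So the dual faces of $K_X+L$ and $K_\orb+\eta$ coincide. This gives the invariants of $L$.

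The same argument applies to $L'$ once we know that $K_{X'/X}-\tau D$ has a positive coefficient along each exceptional divisor whose center meets $X^\circ$. Let $\alpha$ be the log discrepancy of such a divisor and $j$ its coefficient in $D$. By transversality, $\alpha\ge\operatorname{ord}(I_E)+n\operatorname{ord}(I_Y)$. If $j=0$, then $\alpha\ge2$. If $j=1$, then $\alpha\ge n+1>1+\tau$. If $j\ge2$, then $\alpha-\tau j\ge j(1+n/2-\tau)\ge3/2$. In each case $\alpha-1-\tau j>0$.
\end{proof}

\section{Rational points in fibers}\label{sec:fibers}

Fix a height function $H$ of $(\cL,c)$, with local raising functions $c_w$. Let $S$ be a finite set of places, containing the infinite ones, outside which all our constructions have good models and $H$ is given by these models.

We call $u=(x,v,v')\in U(F)$ \emph{integral} if it lies in $X^\circ(\cO_S)$. In that case, $v$ generates the $\cO_S$-lattice $\Lambda=u^*(\cF(-1)\otimes\cH^k)$, and the entries of $v'$ lie in $\Lambda'=u^*\cN$. The group $\SL_m(\cO_w)$ is transitive on the generating tuples of $\Lambda\otimes\cO_w$. Hence every generating tuple of $\Lambda$, together with every tuple in $\Lambda'$, gives an integral point with the same contact orders as $u$.

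\begin{defn}[Packets]
We call this set of points the \emph{packet} $(x,\Lambda)$. Let $\fe\subset\cO_S$ be the pullback of $I_E$, and let $\fd$ be the largest divisor of $\fe$ with $\fd^2\mid\fe$. The packet is \emph{transversal} if $\fd=(1)$. Its \emph{height} is
\[
h=H_\cL(x)\prod_{w\in S}q_w^{c_w(x)}\prod_{w\notin S}q_w^{\sum_\cY c(\cY)\operatorname{ord}_w(u^*E_\cY)} .
\]
\end{defn}

Lemma \ref{lem:arc} has two consequences. Over each $x\in\cX\langle F\rangle$ there is exactly one transversal packet, and its height is $H(x)$. For each $R$, there are $O_R(1)$ packets over $x$ with $\N\fd\le R$, and they have $h\asymp_RH(x)$.

Since $\det\cV=\cL^\kappa$, the metric on $\cL$ defines a Haar measure on $\cV_x\otimes F_S$. We multiply it by $\prod_{w\in S}q_w^{-\kappa c_w(x)}$. The determinant of $\Lambda^m\oplus\Lambda'^m$ is $u^*\cH^\kappa$, so this lattice has covolume a constant times $h^{-\kappa}$.

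For a continuous compactly supported function $\phi$ on $U(F_S)$, let $I_\phi(x)$ be its integral over the fiber. The space $\cX\langle F_S\rangle$ is compact and $\pi$ is smooth with rational fibers, so some $\phi\ge0$ has $I_\phi>0$ everywhere. Dividing by $I_\phi$, we can arrange that $I_\phi=1$.

We will repeatedly use a consequence of Minkowski's second theorem:
\begin{equation}\label{eq:span}
\begin{gathered}
\text{if the points of a lattice in a ball span the ambient space,}\\
\text{then their number is }O(\text{volume}/\text{covolume}).
\end{gathered}
\end{equation}

\begin{prop}\label{prop:fiber}
There is a dense open substack $\cX_0\subset\cX$ such that the following hold for packets over $\cX_0$, as $h\to\infty$.
\begin{enumerate}
\item Let $\fb$ be $(1)$ or $\fd$. Sum over the generating tuples $v$ of $\Lambda$ with $v_1\in\fb\Lambda$, and over $v'\in\Lambda'^m$. Then
\[
\sum\phi(x,v,v')=\gamma(\fb)\,h^\kappa\,(I_\phi(x)+o(1)),
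\]
where $\gamma(\fb)\asymp\N\fb^{-n}$ depends only on $\fb$ and $S$.
\item For each thin subset $Z\subset U(F)$, there is a full thin subset $T_Z\subset\cX\langle F\rangle$, independent of $H$ and $S$, with the following property. If $x\notin T_Z$, then only $o(h^\kappa\N\fd^{-n})$ points of the packet lie in $Z\cap\operatorname{supp}\phi$.
\end{enumerate}
\end{prop}

\begin{proof}
In this proof, $C$ denotes exponents that do not depend on $k$ or $Z$. Choose an ample $A$ such that $\cO(1)+A$ is ample on $\PP(\cE)$. Since $\cL$ is big and $c$ is positive, $H_A(x)\,\N\fe\ll h^C$ on a dense open substack $\cX_0$.

Turn each $\cO_S$-lattice into a $\ZZ$-lattice by bounding its vectors at the finite places of $S$. Nonzero vectors of $u^*\cF(-1)$ have length $\gg h^{-C}$, because $H_{\cO(1)}\gg H_A^{-1}$. The covolume of this lattice is $\ll h^C$ by Lemma \ref{lem:K}. So all its successive minima are $\ll h^C$. It follows that the successive minima of $\fd\Lambda$ and $\Lambda'$ are
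\begin{equation}\label{eq:minima}
\ll h^{C-k/[F:\QQ]} .
\end{equation}

(1) The functions $\phi(x,\cdot)$ are equicontinuous, with uniformly bounded supports. By \eqref{eq:minima}, Riemann sums give the expected formula when generation is imposed at finitely many primes only.

Suppose that $v$ spans but fails to generate at a prime of norm $q$. Then it lies in one of $O(q^{n-1})$ sublattices of index $q$. Apply \eqref{eq:span} in this sublattice to $v_2,\dots,v_m$. Such tuples make up a proportion $O(q^{n-1}q^{1-m})=O(q^{-2})$, so the sieve converges. The product of the local densities is $\asymp\N\fb^{-n}$.

(2) A proper closed subset of $U$ meets the fibers over a dense open substack in hypersurfaces of bounded degree. It remains to treat a generically finite cover $W\to U$ of degree at least two.

Over a dense open substack, factor $W\to\cX$ as $W\to\cW\to\cX$, where the first map has geometrically irreducible fibers and the second is finite \'etale. If $W\to U\times_\cX\cW$ is birational, then $\cW\to\cX$ is thin, and we put its image in $T_Z$. We also put in $T_Z$ the closed substacks discarded so far.

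For $x\notin T_Z$, the set $Z\cap\cV_x$ then lies in a hypersurface together with the images of boundedly many geometrically irreducible covers of degree at least two. Restrict scalars to $\QQ$ and use a reduced basis of the lattice. The support of $\phi$ lies in a box with $O(h^\kappa)$ lattice points. By \eqref{eq:minima}, its sides are at least $R=h^{k/[F:\QQ]-C}$. The covers are given by monic equations of bounded degree. Their coefficients are $h^{O_{Z,k}(1)}$, since they are specializations of fixed equations at points of polynomially bounded height.

By Bertini's theorem, there is a bounded integral direction such that the lines in this direction have irreducible preimages, apart from those in a hypersurface of bounded degree. Hypersurfaces contain a proportion $O(R^{-1})$ of the box.

On the remaining lines we use the following case of \cite[Th.~15]{HB}. Let $g\in\ZZ[t,y]$ be absolutely irreducible of bounded degree, monic of degree at least two in $y$, and with coefficients $R^{O(1)}$. Then $g(t,y)$ has an integral root for only $O(R^{1/2+\epsilon})$ integers $|t|\le R$.

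Thus $Z$ occupies a proportion $O(R^{-1/3})$ of the box. As $\N\fd\ll h^C$, this is $o(\N\fd^{-n})$ for large $k$.
\end{proof}

\begin{rem}
The variety $X$ depends on $k$, and its thin subset is given only afterwards. It is therefore essential that the coefficients of the covers cost no more than $R^\epsilon$.
\end{rem}

\section{From varieties to stacks}\label{sec:main}

\begin{thm}\label{thm:main}
Let $\cX$ be a nice stack with geometrically rationally connected coarse moduli space. Let $\cL$ be big and $c$ positive and rational, with $a(\cL,c)=1$. Then $\BM(X,L)$ and $\BM(X',L')$ together imply $\BM(\cX,\cL,c)$.
\end{thm}

\begin{proof}
By Corollary \ref{cor:ab}, the three assertions involve the same function $\Phi$. Let $Z_0\subset X(F)$ be a full thin subset containing $X\setminus U$, the locus $v'=0$, and the thin subsets provided by the two hypotheses.

Let $T_0$ consist of $T_{Z_0}$, the complement of $\cX_0$, and a thin subset outside which $\#\Aut(x)$ is constant. The last one exists because each component of the inertia stack is either thin or birational over $\cX$. Given a full thin subset $T\supset T_0$ and a height $H$, put $Z=Z_0\cup\pi^{-1}(T)$. This is a full thin subset. From now on, we consider only points outside $Z$ and packets over points outside $T$.

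Fix $S$ as in Section \ref{sec:fibers} and $\phi\ge0$ with $I_\phi=1$. Choose the metric on $L$ at the places of $S$ so that $H_L=h^{1+\kappa}$ on the integral points in $\operatorname{supp}\phi$. There are finitely many packets of bounded height, by Lemma \ref{lem:arc} and \cite[Prop.~4.8]{DY}.

\emph{Step 1: the boundary.} We have $H_{L'}\ll H_L/H_\partial$ on $U(F)$. So $\BM(X',L')$ gives
\begin{equation}\label{eq:tail1}
\#\{u\mid H_L(u)\le B,\ H_\partial(u)>R\}\ll\Phi(B)/R .
\end{equation}

\emph{Step 2: tangency.} Consider a packet with $h\asymp B$ large and $\N\fd\asymp R$. By Proposition \ref{prop:fiber}, it has $\gg B^\kappa R^{-n}$ points in $\operatorname{supp}\phi$ that lie outside $Z$ and satisfy $v_1\in\fd\Lambda$. At these points, $I_E+I_Y^2$ pulls back into $\fd^2$. Hence $H_D\gg R^2$, and
\[
H_{L'}\ll B^{1+\kappa}R^{-n-1/2}.
\]
By $\BM(X',L')$, there are only $O(\Phi(B)R^{-1/2})$ such packets. Summing over dyadic ranges gives, for $R\ge1$,
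\begin{equation}\label{eq:tail2}
\#\{\text{packets}\mid h\le B,\ \N\fd\ge R\}\ll\Phi(B)R^{-1/2}.
\end{equation}

\emph{Step 3: existence of the limit.} For a set of places $S'\supset S$, let $M_{S'}(B)$ be the sum of $\phi(u)$ over the points with $H_L(u)\le B$ that satisfy the following at each place of $S'\setminus S$: they are integral, and have contact order at most one with $E$.

For finite $S'$, these conditions are open and closed, so $M_{S'}(B)/\Phi(B)$ converges by Lemma \ref{lem:test}. Let $M(B)$ be the sum obtained when $S'$ is the set of all places. If $S'$ contains the primes of norm at most $R$, then \eqref{eq:tail1}, \eqref{eq:tail2} and Proposition \ref{prop:fiber}(1) give
\[
M_{S'}(B)-M(B)\ll\Phi(B)R^{-1/2}.
\]
Hence $M(B)/\Phi(B)$ converges.

The sum $M(B)$ runs over the transversal packets. By Proposition \ref{prop:fiber},
\[
M(B^{1+\kappa})=\sum_{x\notin T,\ H(x)\le B}\frac{\gamma(1)+o(1)}{\#\Aut(x)}\,H(x)^\kappa ,
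\]
where $o(1)$ tends to zero as $H(x)\to\infty$. Partial summation now gives
\[
\#\{x\notin T\mid H(x)\le B\}=(C+o(1))\Phi(B)
\]
for some $C\ge0$.

\emph{Step 4: positivity.} Suppose that $C=0$. For every admissible $S$, the packets with $h\le B$ then number $o(\Phi(B))$. This is clear for bounded $\N\fd$, and \eqref{eq:tail2} handles the rest.

By \eqref{eq:tail1} and $\BM(X,L)$, for some $R$ there are $\gg\Phi(B)$ points with $H_L\le B$ and $H_\partial\le R$. After enlarging $S$, these points are integral and lie in a compact subset of $X^\circ(F_S)$.

Sort them by their dyadic distances $\epsilon_w\le1$ from $E$ at the places $w\in S$, and by the nearby components $E_{\cY_w}$. Then
\[
H_L\asymp h_1^{1+\kappa},\qquad\text{where }h_1=h\prod\epsilon_w^{-c(\cY_w)}.
\]
Cover the compact set by finitely many charts \eqref{eq:chart}. By \eqref{eq:basis}, for fixed $x$ and fixed distances, $(v,v')$ lies in one of boundedly many products of balls. Each has volume $\ll\prod\epsilon_w^{-\kappa c(\cY_w)}$, since the determinant of the bundle is $\cH^\kappa$.

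As $v$ spans and $v'\ne0$, \eqref{eq:span} shows that each packet contributes $O(h_1^\kappa)$ points. The total is therefore
\[
\ll B^{\kappa/(1+\kappa)}\sum_{(\epsilon_w,\cY_w)}\#\Bigl\{\text{packets}\Bigm|h\ll B^{1/(1+\kappa)}\prod\epsilon_w^{c(\cY_w)}\Bigr\}.
\]
Since $c$ is positive, this is $o(\Phi(B))$ by dominated convergence. We have reached a contradiction.
\end{proof}

\section{Zero-dimensional stacks; Malle's conjecture}\label{sec:malle}

Let $G\ne1$ be a transitive permutation group, and let $\ind(G)$ be the least index of a nontrivial element. Take $\cX=\B G$ and $c=\ind/\ind(G)$. Then the norm of the discriminant is $H^{\ind(G)}$ for a suitable height $H$. Moreover, $a(\cO,c)=1$, and $b=b(\cO,c)$ is the number of $F$-conjugacy classes of minimal index \cite[Ex.~4.12, \S9.4]{DY}. The varieties $X$ and $X'$ are birational to a linear quotient $V/G$.

\begin{cor}\label{cor:malle}
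Suppose that $\BM(X,L)$ and $\BM(X',L')$ hold.
\begin{enumerate}
\item For every sufficiently large finite Galois extension $F'/F$, consider the $G$-extensions whose Galois closure is linearly disjoint from $F'$. The number of those with discriminant at most $B$ is asymptotic to $CB^{1/\ind(G)}(\log B)^{b-1}$, with $C>0$.
\end{enumerate}
Suppose in addition that the corresponding assertions hold for the twisted forms of the subgroups of $G$.
\begin{enumerate}
\item[(2)] The number of all $G$-extensions with discriminant at most $B$ is $\gg B^{1/\ind(G)}$ and $\ll_\epsilon B^{1/\ind(G)+\epsilon}$.
\item[(3)] If each conjugacy class of minimal index generates $G$, then the formula in (1) holds with no disjointness condition. This covers $S_n$ in degree $n$ and all simple groups.
\end{enumerate}
\end{cor}

\begin{proof}
A thin morphism to $\B G$ corresponds to a transitive $G\times\operatorname{Gal}(F'/F)$-set with at least two elements, for some $F'$. A torsor lifts if and only if the image of the absolute Galois group in this product has a fixed point. So the torsors that are disconnected over $F'$ form a full thin subset, which contains $T_0$ when $F'$ is large. Theorem \ref{thm:main} gives (1).

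A thin subset is covered by finitely many classifying stacks of smaller group schemes, and $c$ pulls back to a function $\ge1$ on their twisted sectors. Induction on the order gives the upper bound in (2), also for each of these group schemes.

Suppose that a connected torsor $x$ lifts to such a stack. Then the stabilizer is a proper subgroup scheme of $\underline{\Aut}(x)$. The Galois group acts on $\underline{\Aut}(x)$ through all inner automorphisms, so this subgroup is geometrically normal. In case (3), it contains no element of minimal index. By the upper bound just proved, such torsors contribute a smaller power of $B$.
\end{proof}

For the converse, we need an adelic form of \eqref{eq:span}.

\begin{lem}\label{lem:vol}
Let $W$ be an $F$-vector space of dimension less than $m$, and let $\Omega$ be a compact neighborhood of $1$ in $\GL_m(\mathbb A_F)$. For every set $\Sigma$ of surjections $F^m\to W$, we have
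\[
\#\Sigma\ll\operatorname{vol}(\Sigma\Omega),
\]
where the volume is the Tamagawa volume in $W^m\otimes\mathbb A_F$. The same holds for products of such spaces.
\end{lem}

\begin{proof}
Each $v\in\Sigma$ defines quotient norms on the completions of $W$. Shrink $\Omega$ to a small symmetric neighborhood. Then $v\Omega^2$ lies in a bounded dilate of the product of the unit balls, and $v\Omega$ fills a positive proportion of that product. By \eqref{eq:span}, $v\Omega^2$ contains $O(\operatorname{vol}(v\Omega))$ rational points. Now sum over a maximal family of disjoint sets $v\Omega$.
\end{proof}

\begin{thm}\label{thm:converse}
Let $\cX=\B G$ for a finite group scheme $G$. Suppose that $\min c=1$ and that
\begin{equation}\label{eq:cond}
jc(\cY)-c(\cY^j)>1\qquad\text{for all }\cY\text{ and all }j\ge2 .
\end{equation}
Then, for large $\lambda$, $\BM(\cX,\cO,c)$ is equivalent to $\BM(X,L)$.
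\end{thm}

\begin{proof}
Let $\omega$ be the standard volume form on $\cV$. A power of it descends to $U$. By \eqref{eq:KX},
\[
\operatorname{div}\omega+L=\sum(c(\cY)-1)E_\cY+\Delta ,
\]
where $\Delta$ is supported on $\partial$ and has coefficients $\lambda+O(1)$. Hence the measure $H_{L,w}^{-1}|\omega|_w$ on $X(F_w)$ is finite. For almost all $w$, it gives mass $O(q_w^{-jc(\cY)})$ to the points having contact order $j$ with $E_\cY$. It gives mass $q_w^{-\lambda+O(1)}$ to the points meeting $\partial$.

On the fiber over $x$, put
\[
\Theta_w=H_{L,w}\,q_w^{-(1+\kappa)c_w(x)},\qquad\Theta=\prod\Theta_w=H_L/H^{1+\kappa},
\]
and use the measures $q_w^{-\kappa c_w(x)}|\omega|_w$. For almost all $w$, the transversal points have $\Theta_w=1$ and measure at most one. By Lemma \ref{lem:arc}(2) and \eqref{eq:cond}, the other points have $\Theta_w\ge q_w$, and $\int\Theta_w^{-1}$ over them is $O(q_w^{-1-\epsilon})$ for a fixed $\epsilon>0$.

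There are boundedly many local torsors at each place. So one finite measure $\mu$ on $\RR_{>0}$ dominates, for every $x$, the distribution of $\Theta$ under the adelic measure weighted by $\Theta^{-1}$. As $X$ is equivariant, $\Omega$ changes $\Theta$ by a bounded factor. By Lemma \ref{lem:vol}, the number of points over $x$ with $v'\ne0$ and $\Theta\asymp R$ is $\ll H(x)^\kappa R\,\mu\{\Theta\asymp R\}$.

Either of the two assertions gives a full thin subset $T_0$ outside which $O(\Phi(B))$ points $x$ have $H(x)\le B$. For $\BM(X,L)$, this follows by applying Proposition \ref{prop:fiber} to the transversal packets. Summing over $x\notin T_0$, we get
\begin{equation}\label{eq:tail3}
\#\{u\mid H_L(u)\le B,\ \Theta(u)>R\}\ll\Phi(B)\,\mu\{\Theta\gg R\}.
\end{equation}
The right side is an arbitrarily small multiple of $\Phi(B)$ for large $R$. For a suitable $S$, the points with $\Theta\le R$ lie in transversal packets and in a compact subset of $U(F_S)$.

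Assume $\BM(X,L)$. Then \eqref{eq:tail3} replaces Steps 1 and 2 in the proof of Theorem \ref{thm:main}. It also gives positivity, since each packet has $O(h^\kappa)$ points in a compact set.

Assume instead $\BM(\cX,\cO,c)$. Enlarge $T_0$ so that $\#\Aut(x)$ is constant outside it. Let $Z$ be a full thin subset containing $\pi^{-1}(T_0)$, $X\setminus U$ and the locus $v'=0$. The set $T_Z$ constructed in Proposition \ref{prop:fiber} has the property that $Z$ contains $\pi^{-1}(T_Z)$ away from a proper closed subset. So $Z$ differs negligibly from $\pi^{-1}(T_0\cup T_Z)$.

Approximate the cutoffs on $\Theta$ by continuous functions, and divide the range of $H(x)/B^{1/(1+\kappa)}$ into short intervals. By Proposition \ref{prop:fiber}(1), the count becomes a sum of $H(x)^\kappa$ with weights depending only on this interval and on the class of $x$ in the finite set $\cX\langle F_S\rangle$. Lemma \ref{lem:test} shows that the count is asymptotic to a positive multiple of $\Phi(B)$. Finally, let $R\to\infty$.
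\end{proof}

\begin{example}
Since $\ind(g^j)\le\ind(g)$, condition \eqref{eq:cond} holds whenever all elements of minimal index are involutions. This includes $S_n$, and every group of even order in its regular representation. For $n\le5$, the assertion for $\B S_n$ follows from the counts with local conditions in \cite{BSW}. So in these cases $\BM(X,L)$ is true.
\end{example}

\section{Peyre's constant revisited}\label{sec:peyre}

In this section, $F=\QQ$ and $X=\mathrm{Hilb}^3(\PP^3)$, a smooth rational variety of Picard number two. Let $A$ be the class induced by $\cO(1)$ on the symmetric power, and let $E=2\delta$ be the divisor of non-reduced subschemes. The nef cone is spanned by $A$ and $2A-\delta$, and $K_X=-4A+\delta$. So $X$ is Fano.

For rational $0<t<1/4$, the class $L_t=A-t\delta$ is ample and $K_X+4L_t=(1-4t)\delta$ is rigid. Hence $a(L_t)=4$ and $b(L_t)=1$.

The formula of \cite{Pey95,BT} expresses the leading constant through a product $\prod\tau_w$ of local measures. If it holds for all adelic metrics outside one exceptional set, then the remaining points are equidistributed for this product measure (cf.\ \cite[Prop.~3.3]{Pey95}).

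\begin{defn}
A probability measure on $X(\mathbb A_\QQ)$ is \emph{of Peyre type} if each of its marginals at finitely many places has a density with respect to $\prod\tau_w$, and this density depends only on the square classes of the discriminants of the local cubic algebras.
\end{defn}

The geometric Picard group of $X\setminus E$ is $\ZZ\oplus\ZZ/2\ZZ$. Its algebraic Brauer classes are therefore, up to constants, the quaternion algebras $(\mathrm{disc},d)$ with $d\in\QQ^\times$. So any reweighting of the product measure by such classes is of Peyre type.

Let $\cU\subset X(\QQ)$ be the set of subschemes that are spectra of cubic fields and do not lie on a line. Its complement is thin.

\begin{thm}\label{thm:peyre}
Let $H_t$ be any height function of $L_t$.
\begin{enumerate}
\item We have $\#\{u\in\cU\mid H_t(u)\le B\}\sim\bigl(\sum_KC_K\bigr)B^4$. Here $K$ runs over cubic fields, $C_KB^4$ is the asymptotic number of points with field $K$, each $C_K$ is positive, and the series converges.
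\item A subset of $\cU$ that is equidistributed for a measure of Peyre type has $o(B^4)$ points of height at most $B$.
\item There is no exceptional set, thin or not, outside which the formula of Peyre and Batyrev--Tschinkel holds for all adelic metrics on $L_t$.
\end{enumerate}
\end{thm}

\begin{proof}
Fix $4t<\sigma<1$, and let $d_K$ be the absolute discriminant of $K$. We first show that, for $R\ge1$,
\begin{equation}\label{eq:cubic}
\#\{u\in\cU\text{ with field }K\mid H_A(u)\le B,\ H_\delta(u)\ge R\}\ll B^4R^{-\sigma}d_K^{-1-(1-\sigma)/2+\epsilon}.
\end{equation}
Such a point is a surjection $\QQ^4\to K$ modulo $K^\times$. Choose representatives using a fundamental domain for $K^\times$ in the id\`eles. Since $\GL_4$ acts on $X$, Lemma \ref{lem:vol} bounds their number by
\[
O\Bigl(B^4R^{-\sigma}\,h_K\mathrm{Reg}_K\,d_K^{-2}\prod_wJ_w\Bigr),
\]
where $J_w$ is the average of $H_{\delta,w}^\sigma$ over $\PP^3(K\otimes\QQ_w)$.

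By the formula for $K_X$, the natural measure of $X(\QQ_w)$ pulls back to $\asymp|d_K|_w^{3/2}H_{\delta,w}$ times the probability measure. As $\sigma<1$, each $J_w$ is finite. In $X(\QQ_p)$, the points having contact order at least one or at least two with $E$ have measure $O(p^{-1})$ or $O(p^{-2})$, respectively. The contact order is the discriminant exponent of an order in $K\otimes\QQ_p$. Hence
\[
J_p=1+O(p^{-2})\quad(p\nmid d_K),\qquad
|d_K|_p^{3/2}J_p\ll|d_K|_p^{1+(1-\sigma)/2}\quad(p\mid d_K).
\]
Together with $h_K\mathrm{Reg}_K\ll d_K^{1/2+\epsilon}$, this proves \eqref{eq:cubic}.

Since $H_t\asymp H_AH_\delta^{-t}$, a dyadic summation gives
\[
\#\{u\in\cU\text{ with field }K\mid H_t(u)\le B,\ H_\delta(u)\ge R\}\ll B^4R^{4t-\sigma}d_K^{-1-(1-\sigma)/2+\epsilon}.
\]
There are $O(B)$ cubic fields with $d_K\le B$, so these bounds are summable over $K$.

For fixed $K$, the points of $\PP^3(K)$ are equidistributed \cite{Pey95}. This gives an asymptotic formula once $H_\delta$ is replaced by a bounded function of finitely many places. The displayed bound allows us to remove this truncation. Dominated convergence over $K$ now proves (1).

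By the Lang--Weil estimate, the three unramified splitting types have $\tau_p$-probabilities tending to $1/6$, $1/2$ and $1/3$. So for large $p$, given that the discriminant is a square, no cubic algebra has probability more than $3/4$.

Fix $K$, and take $j$ large primes at which its discriminant is a square. For a measure of Peyre type, the probability of agreeing with $K$ at all these primes is at most $(3/4)^j$. Thus each field has density zero in an equidistributed subset. By (1), finitely many fields account for all but $\epsilon B^4$ points of $\cU$. This proves (2).

For the product measure, the adelic points that are collinear, or that are reducible at every prime, form a closed null set. If the formula held, $\cU$ would therefore contain an equidistributed subset with $\gg B^4$ points. This contradicts (2), and proves (3).
\end{proof}

\begin{rem}
For $t=0$, sums over fields of this kind are familiar from the counting of algebraic points of fixed degree \cite{Gui}. In the language of stacks, $E$ plays the role of the sector of transpositions in $\B S_3$. For $t<1/4$ it lies in the adjoint divisor. The sum over $S_3$-torsors then converges, and each torsor keeps a positive share, as happens for the unbalanced heights of \cite{LS}.
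\end{rem}

\end{document}
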